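\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Heff}{H_{\mathrm{eff}}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}

\begin{document}
\title{\textbf{Optimal convergence of the hyperoctahedral expansion for effective Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brouder and Patras expanded the effective adiabatic evolution operator $U_{GL}$ of a Hamiltonian $H_0+V$ as a formal series over signed permutations. We prove that this operator exists, and that the series converges geometrically and uniformly in the adiabatic limit, as soon as $\|V\|<d/2$. Here $d$ is the distance between the energies of the model space and the rest of the spectrum, and the two sets may be interlaced in any way. If $P$ is the projection on the model space, we obtain $\|U_{GL}-P\|\le\tan(\pi\|V\|/2d)$. The threshold, the rate of convergence and this bound are all optimal. As an application, we prove the conjecture that the optimal constant in the subspace perturbation problem of Kostrykin, Makarov and Motovilov is $1/2$, and we determine the best bound on the rotation of a spectral subspace.
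\end{abstract}

\section*{Introduction}

The first two sections recall the main theorem of Brouder and Patras \cite{BP}, namely the expansion
$$U_{GL}=\lim_{\epsilon\to0}\Big(P+(1-P)\sum_{n\ge1}\langle R^n_\emptyset\rangle P\Big),$$
and what is known about its validity. The theorem is an identity of formal series. The invertibility of the operator by which one divides to form $U_{GL}$ is a hypothesis in \cite{BP}, and neither the sum nor the limit is shown there to converge. Our purpose is to establish all three properties under the best possible condition on the norm of the perturbation.

The third section translates the problem into differential equations in the coupling constant. In the fourth, we bound the evolved projection on the model space for complex couplings, independently of the switching rate and of the number of spectral gaps.

The fifth section contains the main new idea. The usual estimates for interlaced spectra bound the sine of an angle by means of a linear commutator equation \cite{BDM,AM,See14}. We bound the angle itself, with the same constant, by counting the sign changes of a periodic function.

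The sixth section proves the convergence of the expansion (Theorem~\ref{main}) and shows that the result is optimal. The last one draws consequences for effective Hamiltonians and spectral subspaces. In particular, a self-adjoint perturbation with $\|V\|<d/2$ turns a spectral subspace by at most $\pi\|V\|/2d$. To our knowledge, even the fact that this angle is less than $\pi/2$ was available only for $\|V\|<0.4548\ldots\,d$ \cite{See18}.

\section{Iterated integrals and signed permutations}\label{s1}

We work in a separable complex Hilbert space. We write $\cB$ for the algebra of bounded operators and $F^\perp:=1-F$ for an orthogonal projection $F$. An inverse such as $(FTF)^{-1}$ is always taken in $F\cB F$, and integrals of operators are strong integrals.

Let $P$ be an orthogonal projection and $h(t)$, $t\le0$, a strongly continuous family in $\cB$ with integrable norm. Put $A(t):=P^\perp h(t)$ and $B(t):=-Ph(t)$. A signed permutation $\bar\sigma$ is a permutation $(\sigma(1),\dots,\sigma(n))$ in which some letters carry a bar. It encodes an integral $\langle\bar\sigma\rangle_t$ over $t_n\le\dots\le t_1\le t$: the $j$-th factor of the integrand is $B(t_{\sigma(j)})$ if the $j$-th letter is barred, and $A(t_{\sigma(j)})$ otherwise. We omit the index $t$ when $t=0$.

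The element $R^n_\emptyset$ of \cite{BP} is the sum of the signed permutations without regression. In these, the first letter may be barred or not, and any other letter is barred exactly when it is smaller than its left neighbour. Set
$$\omega_0:=P,\qquad \omega_n(t):=P^\perp\langle R^n_\emptyset\rangle_tP\quad(n\ge1).$$
For instance,
$$\omega_2(t)=\int_{t_2\le t_1\le t}\big(A(t_1)A(t_2)+A(t_2)B(t_1)\big)P.$$
Let $U(t)$ be the Picard series solving $U'=\lambda hU$, $U(-\infty)=1$. The parameter $\lambda$ will be called the coupling constant.

\begin{prop}[Brouder and Patras]\label{formal}
As formal series in $\lambda$,
$$U(t)P\,(PU(t)P)^{-1}=\sum_{n\ge0}\lambda^n\omega_n(t).$$
\end{prop}

We recall a short derivation, based on the decomposition used in \cite{BMP}. The factor $P^\perp$ removes the permutations whose first letter is barred. Cut each of the others at the letter $1$. This letter is barred unless it comes first, and the next letter is never barred. Summing over the relative orders of the times on the two sides makes the two integrations independent, so that
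$$\omega_n'=P^\perp h\,\omega_{n-1}-\sum_{k=1}^{n-1}\omega_k\,h\,\omega_{n-1-k}.$$
Hence $\omega=\sum\lambda^n\omega_n$ solves $\omega'=\lambda(h\omega-\omega h\omega)$ with $\omega(-\infty)=P$. So does $UP(PUP)^{-1}$, and the solution is unique order by order.

\section{The convergence problem in time-dependent perturbation theory}\label{s2}

From now on $H_0$ is a self-adjoint operator, possibly unbounded, with spectral measure $E$. We assume only that its spectrum splits into two nonempty parts,
$$\spec H_0=\Sigma_0\cup\Sigma_1,\qquad d:=\dist(\Sigma_0,\Sigma_1)>0.$$
The model space is the range of $P:=E(\Sigma_0)$. The spectrum may be continuous, and the two parts may alternate infinitely often. The degenerate ground state considered in \cite{BP} is the case where $\Sigma_0$ consists of the lowest point of the spectrum.

The perturbation $V$ is a bounded operator of norm $v>0$, not necessarily self-adjoint, and $H:=H_0+V$. Write $\alpha_t(T):=\ee^{itH_0}T\ee^{-itH_0}$. Adiabatic switching at the rate $\epsilon>0$ corresponds to $h(t)=-i\ee^{\epsilon t}\alpha_t(V)$. We denote by $U_\epsilon(t)$ the Picard series at $\lambda=1$ and put
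$$\omega^\epsilon_n:=P^\perp\langle R^n_\emptyset\rangle P.$$
Morita's extension \cite{Mor} of the formula of Gell-Mann and Low \cite{GL} is
$$U_{GL}(\epsilon):=U_\epsilon(0)P\,(PU_\epsilon(0)P)^{-1},\qquad U_{GL}:=\lim_{\epsilon\to0}U_{GL}(\epsilon),$$
whenever the inverse and the limit in norm exist.

The closest earlier work is that of Brouder, Mestre and Patras \cite{BMP}. They group the $n!$ integrals of order $n$ into terms indexed by binary trees, whose number grows only exponentially. For a model space spanned by the lowest eigenstates of an operator with discrete spectrum, they show that each term has an adiabatic limit. They also obtain the limit $U_{GL}$ non-perturbatively, with invertibility as an assumption. For a general spectrum, Szab\'o et al.\ \cite{SGF} prove that the time-independent series of Bloch \cite{Blo} converges when $v<d/4\pi$; see \cite{SYB} for the time-dependent Bloch equation.

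The condition $v<d/2$ is classical for the perturbation series of the \emph{projection} on an isolated eigenspace \cite{Kato}. Motovilov and Shkalikov \cite{MS} showed that it also controls the Riesz projections of $H$ in the presence of infinitely many gaps. But $U_{GL}$ requires more, namely that the perturbed subspace be a graph over the model space. For self-adjoint $V$, this means $\|P-Q\|<1$, where $Q$ is the spectral projection of $H$ for the open $d/2$-neighbourhood of $\Sigma_0$.

Whether $v<d/2$ implies $\|P-Q\|<1$ is the subspace perturbation problem of Kostrykin, Makarov and Motovilov \cite{KMM}. The answer is known to be positive if the convex hull of one of the two parts does not meet the other \cite{DK,KMM}. In general the inequality was proved for $v/d<2/(2+\pi)$ in \cite{KMM}, for $v/d<0.4541\ldots$ by Albeverio and Motovilov \cite{AM}, and for $v/d<0.4548\ldots$ by Seelmann \cite{See18}. The last two articles record the conjecture that $1/2$ is the right value.

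These works rest on the following result \cite{BDM,AMM}, stated in this form in \cite[Sect.~3]{See14}. We shall use it only to prove continuity statements.

\begin{prop}\label{sylv}
Let $M_0,M_1$ be self-adjoint operators on two Hilbert spaces, with spectra at distance at least $\rho>0$. For every bounded $Z$ there is a unique bounded $Y$ that maps the domain of $M_0$ into that of $M_1$ and satisfies $M_1Y-YM_0=Z$ there. Moreover $\|Y\|\le\frac{\pi}{2\rho}\|Z\|$.
\end{prop}

\section{Differential algebras of power series}\label{s3}

Let $\cC$ be the set of $T\in\cB$ that preserve the domain of $H_0$ and for which $[H_0,T]$ extends to a bounded operator $\delta T$. It is standard \cite[Chap.~5 and 6]{ABG} that $T\in\cC$ if and only if $t\mapsto\alpha_t(T)$ is Lipschitz in norm, and that this map then has the strong derivative $i\alpha_t(\delta T)$. The set $\cC$ is an algebra, stable under adjoints and under inversion in $\cB$. The map $\delta$ is a closed derivation, with $\delta(T^*)=-(\delta T)^*$, and it vanishes on the spectral projections of $H_0$. For $\eta>0$, the map $\delta-i\eta:\cC\to\cB$ is bijective, with inverse $Z\mapsto i\int_{-\infty}^0\ee^{\eta t}\alpha_t(Z)\,\dd t$.

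For a series $Y=\sum Y_n\lambda^n\in\cB[[\lambda]]$, we set $\|Y\|_r:=\sup_{|\lambda|<r}\|Y(\lambda)\|$ if $Y$ converges in this disc, and $\|Y\|_r:=\infty$ otherwise. Cauchy's inequalities read $\|Y_n\|\le r^{-n}\|Y\|_r$. They show that a bound $\|Y\|_r\le K$ is preserved under coefficientwise limits in norm.

Fix $\epsilon>0$ and consider the derivation
$$D:=\delta-i\epsilon\lambda\partial_\lambda:\ \cC[[\lambda]]\longrightarrow\cB[[\lambda]].$$
It commutes with left and right multiplication by spectral projections of $H_0$. It is bijective between series without constant term, and
\begin{equation}\label{Dinv}
(D^{-1}Z)(\lambda)=i\int_{-\infty}^0\alpha_t\big(Z(\lambda\ee^{\epsilon t})\big)\,\dd t.
\end{equation}

It will be useful to replace $\lambda V$ by any $W\in\cB[[\lambda]]$ without constant term. Let $U=U[W]$ be the unique solution of $DU=-WU$ with constant term $1$. Iterating (\ref{Dinv}) shows that $U$ is the Picard series of $-i\alpha_t(W(\lambda\ee^{\epsilon t}))$, taken at $t=0$. The inverse $U^{-1}$ is the analogous series with the opposite sign and the opposite order of factors. By Schwarz's lemma, $\|W(\lambda\ee^{\epsilon t})\|\le\ee^{\epsilon t}\|W\|_r$ for $|\lambda|<r$ and $t\le0$. Therefore
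\begin{equation}\label{crude}
\|U[W]^{\pm1}\|_r\le\exp(\|W\|_r/\epsilon).
\end{equation}
For $W=\lambda V$, the equation $DU=-WU$ goes back to \cite{GL}.

If $F$ is a spectral projection of $H_0$, we define
$$\Pi_F=\Pi_F[W]:=UFU^{-1},\qquad X_F=X_F[W]:=F^\perp UF\,(FUF)^{-1}.$$
The series $\Pi_F$ is the unique solution with constant term $F$ of
\begin{equation}\label{heis}
D\Pi_F=-[W,\Pi_F].
\end{equation}

\begin{lem}\label{ident}
With $X:=X_F$ and $\tilde X:=X_{F^\perp}$, we have
\begin{eqnarray}
DX&=&-(F^\perp-X)\,W\,(F+X),\label{ricc}\\
\Pi_F&=&(F+X)(1-\tilde XX)^{-1}(F-\tilde X),\label{PiX}\\
F+X&=&\Pi_FF\,(F\Pi_FF)^{-1}.\label{XPi}
\end{eqnarray}
If $\|W\|_r$ and $\|X\|_r$ are finite, then $FU(\lambda)F$ is invertible for $|\lambda|<r$, and $U(\lambda)F\,(FU(\lambda)F)^{-1}=F+X(\lambda)$.
\end{lem}

Indeed, $UF=(F+X)FUF$, whence $D(FUF)=-W_1FUF$ with $W_1:=FW(F+X)$. Applying $D$ to the first of these identities gives (\ref{ricc}), which is a form of Bloch's equation. Next,
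$$(F-\tilde X)(F+X)=(1-\tilde XX)F,\qquad (F-\tilde X)(F^\perp+\tilde X)=0.$$
So the right-hand side of (\ref{PiX}) fixes $UF$ and annihilates $UF^\perp$, which proves (\ref{PiX}). Formula (\ref{XPi}) results from $\Pi_FF=UF\cdot FU^{-1}F$. Finally $FUF+F^\perp=U[W_1]$, and this operator is invertible throughout the disc by (\ref{crude}). The Lemma follows.

In the case of interest we write $\Pi^\epsilon:=\Pi_P[\lambda V]$ and $X^\epsilon:=X_P[\lambda V]$. By Proposition~\ref{formal},
$$X^\epsilon=\sum_{n\ge1}\lambda^n\omega^\epsilon_n .$$
The next statement extends the termwise limit of \cite{BMP} to our setting.

\begin{lem}\label{termwise}
As $\epsilon\to0$, the series $X^\epsilon$ and $\Pi^\epsilon$ converge coefficientwise in norm to series $X^0=\sum_{n\ge1}\lambda^n\omega^0_n$ and $\Pi^0$, still related by (\ref{XPi}). The series $\Pi^0$ is an idempotent of $\cC[[\lambda]]$, and $\delta\Pi^0=-\lambda[V,\Pi^0]$.
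\end{lem}

To see this, let $\Gamma$ be the bounded inverse of $\delta$ on $P^\perp\cB P$ given by Proposition~\ref{sylv}. Equation (\ref{ricc}) reads $(\delta-in\epsilon)\omega_n^\epsilon=Z_n$, where $Z_n\in P^\perp\cB P$ is a fixed polynomial in $P,V,\omega^\epsilon_1,\dots,\omega^\epsilon_{n-1}$. For small $\epsilon$ we get $\omega^\epsilon_n=(1-in\epsilon\Gamma)^{-1}\Gamma Z_n$, which converges by induction on $n$. The same holds for $X_{P^\perp}$, hence for $\Pi^\epsilon$ by (\ref{PiX}). Since $\delta$ is closed, we may pass to the limit in each coefficient of (\ref{heis}).

\section{Gaps and bands}\label{s4}

The bound (\ref{crude}) is useless as $\epsilon\to0$, and we now replace it by a uniform one. The starting point is Heinz's integral formula for commutator equations \cite{Hei,BDM}. In this formula, the switching amounts to a rotation of the coupling constant.

\begin{lem}\label{heinz}
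Let $I,I'$ be intervals, possibly unbounded, at distance at least $\rho>0$. For $Y\in\cC[[\lambda]]$ without constant term,
$$\|E(I)\,Y\,E(I')\|_r\le\rho^{-1}\|DY\|_r.$$
\end{lem}

Suppose that $I$ lies to the right of $I'$. After adding a constant to $H_0$, we have $I'\subset(-\infty,0]$ and $I\subset[\rho,\infty)$. For $s\ge0$, the map
$$\beta_s(T):=\ee^{-sH_0}E(I)\,T\,E(I')\ee^{sH_0}$$
has norm at most $\ee^{-s\rho}$. Put $Z:=DY$. Between vectors of the domain of $H_0$, the derivative of $\ee^{in\epsilon s}\beta_s(Y_n)$ is $-\ee^{in\epsilon s}\beta_s(Z_n)$. If $\|Z\|_r$ is finite, we integrate and sum over $n$ to obtain
$$E(I)\,Y(\lambda)\,E(I')=\int_0^\infty\beta_s\big(Z(\lambda\ee^{i\epsilon s})\big)\,\dd s\qquad(|\lambda|<r),$$
which gives the bound. If $I$ lies to the left of $I'$, the same computation applies to $-H_0$ and $-\epsilon$.

Until the end of the proof of Theorem~\ref{unif}, we assume $\|W\|_r\le w<d/2$ and set
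$$\kappa:=\tan\Big(\frac12\arcsin\frac{2w}{d}\Big)<1,\qquad\mbox{so that}\quad w(1+\kappa^2)=d\kappa.$$

\begin{prop}\label{onegap}
Let $c\in\R$ be at distance at least $d/2$ from $\spec H_0$, and let $F$ be $E((-\infty,c))$ or $E((c,\infty))$. Then $\|X_F\|_r\le\kappa$ and, for every interval $I$,
$$\|E(I)(\Pi_F-F)E(I)\|_r\le\frac1{1-\kappa^2}\Big(\frac12+\frac{\dist(c,I)}d\Big)^{-2}.$$
\end{prop}

Notice first that, for an operator $Y=F^\perp YF$, both $F+Y$ and $F^\perp-Y$ have norm at most $(1+\|Y\|^2)^{1/2}$. By Lemma~\ref{heinz}, the map
$$Y\longmapsto-D^{-1}\big((F^\perp-Y)W(F+Y)\big)$$
therefore preserves the set of series $Y=F^\perp YF$ without constant term such that $\|Y\|_r\le\kappa$. By (\ref{ricc}), its $j$-th iterate at $0$ agrees with $X_F$ up to order $j$. Hence $\|X_F\|_r\le\kappa$ and $\|DX_F\|_r\le d\kappa$. The same bounds hold for $X_{F^\perp}$.

Formula (\ref{PiX}) now gives $\|\Pi_F-F\|_r\le1+\frac{1+\kappa^2}{1-\kappa^2}=\frac2{1-\kappa^2}$. This settles the case where $\ell:=\dist(c,I)$ vanishes. Let $\ell>0$. Replacing $F$ by $F^\perp$ only changes the sign of $\Pi_F-F$, so we may assume $E(I)F=0$. In the notation of Lemma~\ref{ident},
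$$E(I)(\Pi_F-F)E(I)=-E(I)X\,(1-\tilde XX)^{-1}\,\tilde XE(I).$$
Now $F$ is the spectral projection of a half-line at distance $\ell+d/2$ from $I$. By Lemma~\ref{heinz}, the norms of $E(I)X$ and $\tilde XE(I)$ are at most $d\kappa/(\ell+d/2)$, and the Proposition follows.

\begin{thm}\label{unif}
For every $\epsilon>0$, we have $\|\Pi_P[W]\|_r\le 666/(1-\kappa^2)$.
\end{thm}

The value of the numerical constant plays no role. The Theorem is a counterpart, for switched perturbations, of the static result of \cite{MS}.

Let $\cG$ be the set of midpoints of those gaps of $\spec H_0$ that have one end in $\Sigma_0$ and the other in $\Sigma_1$. Its points are at distance at least $d/2$ from the spectrum and at least $d$ from each other. Such a gap lies between any point of $\Sigma_0$ and any point of $\Sigma_1$. Hence each component of $\R\setminus\cG$, which we call a band, meets at most one of these two sets. It follows that $P$ is a strong limit of spectral projections $F$ of finite unions of bands. As $U(\lambda)FU(\lambda)^{-1}$ then tends strongly to $\Pi_P(\lambda)$, it is enough to bound $T:=\Pi_F$ for such an $F$. The number $m:=\|T\|_r$ is finite by (\ref{crude}).

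We first estimate $T$ near the diagonal. With $F_c:=E((-\infty,c))$, we can write $F=\eta+\sum_{c\in\cG}\eta_cF_c$, where $\eta\in\{0,1\}$, $\eta_c\in\{0,\pm1\}$ and the sum is finite. Thus $T-F=\sum_c\eta_c(\Pi_{F_c}-F_c)$. Let $I$ be an interval of length $24d$. Its closure contains at most $25$ points of $\cG$, and Proposition~\ref{onegap} gives
\begin{equation}\label{near}
\|E(I)TE(I)\|_r\le1+\frac1{1-\kappa^2}\Big(25\cdot4+2\sum_{j\ge0}\big(j+\tfrac12\big)^{-2}\Big)\le\frac{111}{1-\kappa^2}.
\end{equation}

Away from the diagonal we use a dyadic decomposition of Whitney type. For $j\ge0$ and $k\in\Z$, put
$$\rho_j:=12\cdot2^jd,\qquad E_{j,k}:=E\big([k\rho_j,(k+1)\rho_j)\big),\qquad T^{(j)}:=\sum_{|k-l|\le1}E_{j,k}TE_{j,l}.$$
By Schur's test, a block matrix with at most three nonzero blocks in each row and each column has norm at most three times the supremum of the norms of its blocks. So (\ref{near}) gives $\|T^{(0)}\|_r\le333/(1-\kappa^2)$, and also $\|T^{(j)}\|_r\le3m$ for all $j$. Between two vectors of bounded spectral support, $T^{(j)}(\lambda)$ and $T(\lambda)$ have the same matrix element for large $j$. Hence $T^{(j)}(\lambda)\to T(\lambda)$ weakly.

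The difference $T^{(j+1)}-T^{(j)}$ consists of the blocks $E_{j,k}TE_{j,l}$ with $|k-l|\ge2$ and $|\lfloor k/2\rfloor-\lfloor l/2\rfloor|\le1$. There are three of them in each row and each column. Each is also a block of $T-F$, between intervals at distance at least $\rho_j$. By (\ref{heis}), $\|D(T-F)\|_r\le2wm\le dm$, so that Lemma~\ref{heinz} bounds each block by $dm/\rho_j$. Altogether,
$$m\le\frac{333}{1-\kappa^2}+\sum_{j\ge0}\frac{3m}{12\cdot2^j}=\frac{333}{1-\kappa^2}+\frac m2,$$
and the Theorem is proved.

From now on we write $r_*:=d/2v$.

\begin{cor}\label{rate}
The series $\Pi^0$ converges for $|\lambda|<r_*$. For $0<r<r_*$ there is a constant $C_1$, depending only on $r/r_*$, such that $\|\Pi^\epsilon-\Pi^0\|_r\le C_1\epsilon/d$ for all $\epsilon>0$.
\end{cor}

Indeed, let $s:=(r+r_*)/2$ and let $K$ be the bound of Theorem~\ref{unif} for $w=sv$. Then $\|\Pi^\epsilon\|_s\le K$ for all $\epsilon$, hence $\|\Pi^0\|_s\le K$, which proves the first claim. For the second we use Kato's adiabatic generator \cite{Kato50},
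$$G:=[\lambda\partial_\lambda\Pi^0,\Pi^0].$$
It has no constant term, and Cauchy's estimate gives $\|G\|_r\le g:=2rK^2/(s-r)$. Since $\Pi^0$ is idempotent, $[G,\Pi^0]=\lambda\partial_\lambda\Pi^0$. With Lemma~\ref{termwise} this yields $D\Pi^0=-[\lambda V+i\epsilon G,\Pi^0]$, that is,
$$\Pi^0=\Pi_P[\lambda V+i\epsilon G].$$
For $|z|<z_0:=(s-r)v/g$ we have $\|\lambda V+zG\|_r\le sv$. Fix $\epsilon$ and $|\lambda|<r$. The value of $\Pi_P[\lambda V+zG]$ at $\lambda$ is holomorphic in $z$, as the Picard series show, and it is bounded by $K$ for $|z|<z_0$. Schwarz's lemma gives $\|\Pi^0(\lambda)-\Pi^\epsilon(\lambda)\|\le2K\epsilon/z_0$ when $\epsilon<z_0$, and this bound is trivial otherwise. Both $K$ and $z_0/d$ depend only on $r/r_*$, whence the Corollary.

\section{Oscillations and rotations}\label{s5}

To pass from $\Pi^0$ to $X^0$ by (\ref{XPi}), we must control the position of the range of $\Pi^0$ with respect to the model space. We begin with a nonlinear variant of Bohr's inequality \cite{Bohr}. In the classical statement, the low frequencies of a function $u$ are supposed to vanish. We make this assumption on $\sin u$ instead.

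\begin{lem}\label{bohr}
Let $N\ge1$ be an integer and $0\le L<N$. Let $u:\R\to[-\pi/2,\pi/2]$ be $2\pi$-periodic and $L$-Lipschitz. If $\sin u$ is orthogonal to all trigonometric polynomials of degree less than $N$, then $|u|\le\pi L/2N$.
\end{lem}

We compare $u$ with the triangular wave, which is extremal in Bohr's inequality, and apply the argument of the Sturm--Hurwitz theorem (see the introduction of \cite{EN}). Suppose the conclusion false. After a translation and a change of sign, $u(0)>\pi L'/2N$ for some $L'$ with $L<L'<N$. Let $\phi$ be the function of period $2\pi/N$ given by
$$\phi(t):=L'\Big(\frac\pi{2N}-|t|\Big),\qquad|t|\le\frac\pi N.$$
Since $\phi(t+\pi/N)=-\phi(t)$, the frequencies of $\sin\phi$ are odd multiples of $N$. So $f:=\sin\phi-\sin u$ is orthogonal to the trigonometric polynomials of degree less than $N$. Since $|\phi|<\pi/2$, the function $f$ has everywhere the sign of $\phi-u$.

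Because $L<L'$, the difference $\phi-u$ is strictly monotone on each of the $2N$ arcs $[j\pi/N,(j+1)\pi/N]$ of the circle. It increases on $[-\pi/N,0]$, decreases on $[0,\pi/N]$ and is negative at $0$, so it has no zero on these two arcs. Thus $f$ has at most $2N-2$ zeros on the circle. Let $t_1,\dots,t_{2k}$ be those at which it changes sign; their number is even and $k<N$. Then
$$p(t):=\prod_{j=1}^{2k}\sin\frac{t-t_j}2$$
is a trigonometric polynomial of degree $k$. The product $fp$ has a constant sign and finitely many zeros, so its integral is not $0$. This contradiction proves the Lemma.

\begin{thm}\label{sine}
If $S\in\cC$ is unitary and $\|\delta S\|<d$, then
$$\|P^\perp SP\|\le\sin\Big(\frac{\pi\|\delta S\|}{2d}\Big).$$
\end{thm}

We reduce to the periodic case by rounding the energies. Let $N$ be an integer so large that $L:=N\|\delta S\|/d+2$ is less than $N$, and let $M:=\lfloor NH_0/d\rfloor$. This self-adjoint operator has integer spectrum. It differs from $NH_0/d$ by an operator of norm at most $1$, so that $\|[M,S]\|\le L$.

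Take unit vectors $x\in\Ran P$ and $y\in\Ran P^\perp$. The curve
$$\gamma(t):=\ee^{itM}S\ee^{-itM}x$$
is $2\pi$-periodic and runs on the unit sphere with speed at most $L$. The geodesic distance from $y$ to $\gamma(t)$ on this sphere is $\arccos\mathrm{Re}\langle y,\gamma(t)\rangle$. Therefore
$$u(t):=\arcsin\mathrm{Re}\langle y,\gamma(t)\rangle$$
is $L$-Lipschitz.

Expand $x$ and $y$ along the eigenspaces of $M$. This exhibits $\langle y,\gamma(t)\rangle$ as a uniform limit of trigonometric polynomials with frequencies $\lfloor Nb/d\rfloor-\lfloor Na/d\rfloor$, where $a\in\Sigma_0$ and $b\in\Sigma_1$. As $|a-b|\ge d$, these integers have modulus at least $N$. Lemma~\ref{bohr} applies and gives $\mathrm{Re}\langle y,Sx\rangle\le\sin(\pi L/2N)$. We let $N\to\infty$ and take the supremum over $x$ and $y$ to obtain the Theorem.

Recall the following facts on a pair of orthogonal projections $P,Q$ (see \cite{KMM2}). The maximal angle $\theta:=\arcsin\|P-Q\|$ is less than $\pi/2$ if and only if $\Ran Q=\Ran(P+Y)$ for a bounded $Y=P^\perp YP$. In that case $\|Y\|=\tan\theta$ and $P^\perp QP=Y(1+Y^*Y)^{-1}$. Since $\|Y\|^2$ is in the spectrum of $Y^*Y$, we get
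\begin{equation}\label{double}
2\|P^\perp QP\|\ge\frac{2\|Y\|}{1+\|Y\|^2}=\sin2\theta.
\end{equation}

\begin{prop}\label{graph}
For complex $\lambda$ with $|\lambda|<r_*$, the range and the kernel of $\Pi^0(\lambda)$ are $\Ran(P+Y)$ and $\Ran(P^\perp+\tilde Y)$, where $Y=P^\perp YP$, $\tilde Y=P\tilde YP^\perp$ and
$$\|Y\|,\ \|\tilde Y\|\le\tan\Big(\frac{\pi|\lambda|v}{2d}\Big)<1.$$
\end{prop}

We apply Theorem~\ref{sine} to a reflection. The use of this reflection comes from Davis and Kahan \cite{DK}, and the final continuity argument is as in \cite{See14}. Write $\Pi:=\Pi^0(\lambda)$. As $\delta$ is closed, $\Pi\in\cC$ and $\delta\Pi=-\lambda[V,\Pi]$. Let $Q$ be the orthogonal projection on $\Ran\Pi$. From $Q\Pi=\Pi$ and $\Pi Q=Q$ we obtain the classical formula
$$Q=\Pi\,(1+\Pi-\Pi^*)^{-1},$$
where the inverse exists because $\Pi-\Pi^*$ is skew-adjoint. So $Q$ belongs to $\cC$ and depends continuously on $\lambda$. Applying $\delta$ to $Q=\Pi Q$ and using $Q^\perp\Pi=0$, we find
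$$Q^\perp(\delta Q)Q=Q^\perp(\delta\Pi)Q=-\lambda\,Q^\perp VQ.$$
The operator $\delta Q$ is skew-adjoint, and it is off-diagonal with respect to $Q$ because $Q^2=Q$. Hence $\|\delta Q\|\le|\lambda|v$. Theorem~\ref{sine}, with $S=2Q-1$, gives
$$2\|P^\perp QP\|\le\sin(\pi|\lambda|v/d)<1.$$
By (\ref{double}), the maximal angle $\theta(\lambda)$ between $P$ and $Q$ never equals $\pi/4$. It is continuous on the disc and vanishes at $0$, so it stays below $\pi/4$. Then (\ref{double}) yields $\theta(\lambda)\le\pi|\lambda|v/2d$, which is the assertion on the range. The same reasoning for $1-\Pi$ and $P^\perp$ gives the assertion on the kernel.

\section{A convergent hyperoctahedral expansion}\label{s6}

We keep the setting of Section~\ref{s2}. Recall that $\omega^\epsilon_n=(1-P)\langle R^n_\emptyset\rangle P$, and that $\omega^0_n$ is its limit as $\epsilon\to0$.

\begin{thm}\label{main}
Assume $v=\|V\|<d/2$, and let $2v/d<q<1$. There are constants $\epsilon_0,C>0$, depending only on $v/qd$, such that the following holds for $0<\epsilon\le\epsilon_0d$.
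\begin{enumerate}
\item The operator $PU_\epsilon(0)P$ is invertible on the model space, and
$$U_{GL}(\epsilon)=P+\sum_{n\ge1}(1-P)\langle R^n_\emptyset\rangle P,\qquad\|(1-P)\langle R^n_\emptyset\rangle P\|\le q^n.$$
\item The adiabatic limit exists in norm and can be taken term by term:
$$U_{GL}=P+\sum_{n\ge1}\omega^0_n,\qquad\|\omega^0_n\|\le\Big(\frac{2v}d\Big)^n.$$
Moreover $\|U_{GL}(\epsilon)-U_{GL}\|\le C\epsilon/d$ and $\|\omega^\epsilon_n-\omega^0_n\|\le Cq^n\epsilon/d$.
\item We have $\displaystyle\|U_{GL}-P\|\le\tan\frac{\pi v}{2d}$.
\item If $V$ is self-adjoint, the range of $U_{GL}$ is the spectral subspace of $H$ for the open $d/2$-neighbourhood of $\Sigma_0$.
\end{enumerate}
If $\Sigma_0$ lies entirely on one side of $\Sigma_1$, as for a degenerate ground state, the first assertion holds for every $\epsilon>0$, with $q=2v/d$.
\end{thm}

We start with the limiting series. Let $|\lambda|<r_*$ and let $Y,\tilde Y$ be as in Proposition~\ref{graph}. As in (\ref{PiX}), we have
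$$\Pi^0(\lambda)=(P+Y)(1-\tilde YY)^{-1}(P-\tilde Y),$$
since the two sides agree on the range and on the kernel of $\Pi^0(\lambda)$. Therefore $P\Pi^0(\lambda)P$ has the inverse $J_0:=P-\tilde YY$, of norm at most $2$, and $\Pi^0(\lambda)PJ_0=P+Y$. This shows that $Y$ is holomorphic in the disc $|\lambda|<r_*$. By Lemma~\ref{termwise}, its Taylor series is $X^0$. Hence
\begin{equation}\label{X0}
\|X^0(\lambda)\|\le\tan(\pi|\lambda|v/2d)<1\qquad(|\lambda|<r_*),
\end{equation}
and Cauchy's inequalities give $\|\omega^0_n\|\le r_*^{-n}$.

Now put $r:=1/q$, so that $1<r<r_*$. With $C_1$ from Corollary~\ref{rate}, set
$$C:=10\,C_1,\qquad\epsilon_0:=\big(1-\tan(\pi rv/2d)\big)/C.$$
Let $\epsilon\le\epsilon_0d$ and $|\lambda|<r$. The difference $\Delta:=\Pi^\epsilon(\lambda)-\Pi^0(\lambda)$ has norm at most $1/10$. By a Neumann series, $P\Pi^\epsilon(\lambda)P$ has an inverse $J_\epsilon$ of norm at most $4$. The function $\Pi^\epsilon(\lambda)PJ_\epsilon$ is then holomorphic for $|\lambda|<r$, and its Taylor series is $P+X^\epsilon$ by (\ref{XPi}). Since $J_\epsilon-J_0=-J_0\Delta J_\epsilon$,
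$$X^\epsilon(\lambda)-X^0(\lambda)=\Delta J_\epsilon-(P+Y)\Delta J_\epsilon.$$
As $\|P+Y\|\le\sqrt2$, we conclude that
\begin{equation}\label{Xeps}
\|X^\epsilon-X^0\|_r\le C\epsilon/d,\qquad\|X^\epsilon\|_r\le1.
\end{equation}
The last part of Lemma~\ref{ident} applies at $\lambda=1$. It shows that $PU_\epsilon(0)P$ is invertible and that $U_{GL}(\epsilon)=P+X^\epsilon(1)$. The first three assertions now follow from (\ref{X0}), (\ref{Xeps}) and Cauchy's inequalities.

When $\Sigma_0$ lies on one side of $\Sigma_1$, Proposition~\ref{onegap} applies to $F=P$. It gives $\|X^\epsilon\|_r\le1$ for all $\epsilon>0$ and all $r<r_*$, and we conclude in the same way.

It remains to identify the range when $V$ is self-adjoint. For $0\le\lambda\le1$, the spectrum of $H_\lambda:=H_0+\lambda V$ lies within distance $v$ of that of $H_0$. Let $Q_\lambda$ be its spectral projection for the open $d/2$-neighbourhood of $\Sigma_0$. On the domain of $H_0$,
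$$H_\lambda\,Q_\lambda^\perp Q_\mu-Q_\lambda^\perp Q_\mu\,H_\mu=(\lambda-\mu)\,Q_\lambda^\perp VQ_\mu .$$
Proposition~\ref{sylv}, with $\rho=d-2v$, gives $\|Q_\lambda^\perp Q_\mu\|=O(|\lambda-\mu|)$. As $Q_\lambda-Q_\mu=Q_\lambda Q_\mu^\perp-Q_\lambda^\perp Q_\mu$, the family $Q_\lambda$ is continuous in norm.

On the other hand $U(\lambda)$ is unitary, so $\Pi^\epsilon(\lambda)$ and its limit $\Pi^0(\lambda)$ are orthogonal projections. The latter commutes with $H_\lambda$, hence with $Q_\lambda$. The distance between two commuting orthogonal projections is $0$ or $1$. Here it is continuous in $\lambda$ and vanishes at $0$, so $\Pi^0(1)=Q_1$. Since $U_{GL}=P+X^0(1)$ has the same range as $\Pi^0(1)$, the proof of the Theorem is complete.

\begin{prop}\label{sharp}
The Theorem is optimal in the following respects, already for self-adjoint $V$.
\begin{enumerate}
\item For every $0<v<d/2$, the equality $\|U_{GL}-P\|=\tan(\pi v/2d)$ can occur.
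\item For every $v>0$, one can have $\limsup\|\omega^0_n\|^{1/n}=2v/d$.
\item For every $v\ge d/2$, the norm limit $U_{GL}$ can fail to exist, even with $\Sigma_0=\{0\}$ and $\Sigma_1=\{d\}$.
\end{enumerate}
\end{prop}

For the first point, take $H_0=-id\,\partial_s$ on $L^2(\R/2\pi\Z)$, with $\Sigma_0=2d\Z$ and $\Sigma_1=d+2d\Z$. The model space consists of the $\pi$-periodic functions. Let $\varphi(s):=\frac vd(\frac\pi2-|s|)$ for $|s|\le\pi$, and let $V$ be the multiplication by $d\cdot\varphi'$, which has norm $v$. Then $H=\ee^{-i\varphi}H_0\ee^{i\varphi}$, so the range of $U_{GL}$ is $\ee^{-i\varphi}\Ran P$. Since $\varphi(s+\pi)=-\varphi(s)$, the multiplication by $\cos\varphi$ commutes with $P$, while $\sin\varphi$ maps $\Ran P$ into $\Ran P^\perp$. Thus $U_{GL}=(1-i\tan\varphi)P$, and $\|U_{GL}-P\|=\tan(\pi v/2d)$.

For the other two points, consider the matrices
$$H_0=\begin{pmatrix}0&0\\0&d\end{pmatrix},\qquad V_\beta=v\begin{pmatrix}\cos\beta&\sin\beta\\ \sin\beta&-\cos\beta\end{pmatrix},\qquad0<\beta\le\frac\pi2.$$
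For $\beta=\pi/2$, the limit of (\ref{ricc}) shows that the nonzero entry $x$ of $X^0$ solves $d\cdot x=-\lambda v(1-x^2)$. Hence $x=\big(d-\sqrt{d^2+4\lambda^2v^2}\,\big)/(2\lambda v)$, whose radius of convergence is $d/2v$.

Finally, let $v\ge d/2$. For fixed $\beta$, the eigenvalues of $H_0+\lambda V_\beta$ are distinct for $0\le\lambda\le1$. Let $p(\lambda)$ be the projection on the ground state. The adiabatic theorem gives $U_\epsilon(0)PU_\epsilon(0)^*\to p(1)$. Explicitly, there is a smooth $M(\lambda)$ with $M(0)=0$ and $[H_0+\lambda V_\beta,M]=\lambda p'$, and the derivative of $U_\epsilon(t)^*\alpha_t\big((p+i\epsilon M)(\ee^{\epsilon t})\big)U_\epsilon(t)$ is $O(\epsilon^2\ee^{\epsilon t})$.

The range of $p(1)$ is spanned by $(\cos\theta_\beta,-\sin\theta_\beta)$, where $0<\theta_\beta<\pi/2$ and
$$\cot2\theta_\beta=\frac{d-2v\cos\beta}{2v\sin\beta}\le\tan\frac\beta2.$$
So for these matrices $\|U_{GL}-P\|=\tan\theta_\beta$, whose lower limit as $\beta\to0$ is at least $1$. In contrast, if $\epsilon$ is fixed and $\beta\to0$, then $U_\epsilon(0)$ tends to a diagonal unitary matrix and $U_{GL}(\epsilon)-P\to0$. Now take the direct sum over $\beta=1/k$, $k\ge1$. Whenever $U_{GL}(\epsilon)$ is defined, it is at distance at least $1$ from its only possible limit. The Proposition follows.

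\begin{rem}
For interlaced spectra, we do not know whether the first assertion of Theorem~\ref{main} remains true for all $\epsilon>0$. This has no bearing on the adiabatic limit.
\end{rem}

\section{Effective Hamiltonians and spectral subspaces}\label{s7}

In this section $V$ is self-adjoint, $v<d/2$, and $Q$ is the spectral projection of $H$ for the open $d/2$-neighbourhood of $\Sigma_0$. The operator $U_{GL}$ was introduced in order to define the effective Hamiltonian $\Heff:=PHU_{GL}$ on the model space, and we consider it first.

\begin{cor}
The operator $\Heff$ is similar to the restriction of $H$ to $\Ran Q$, by a similarity of condition number at most $1/\cos(\pi v/2d)<\sqrt2$. For every $N\ge0$,
$$\Big\|\Heff-PHP-\sum_{n=1}^NPV\omega^0_n\Big\|\le v\,\frac{(2v/d)^{N+1}}{1-2v/d}.$$
\end{cor}

Indeed, $U_{GL}:\Ran P\to\Ran Q$ has the inverse $P$ and norm at most $1/\cos(\pi v/2d)$. It preserves the domain of $H_0$, because it equals $\Pi^0(1)P\,(P\Pi^0(1)P+P^\perp)^{-1}\in\cC$. As $\Ran Q$ reduces $H$, we get $HU_{GL}=U_{GL}\Heff$. The estimate comes from $\Heff=PHP+PV(U_{GL}-P)$ and Theorem~\ref{main}.

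The next statement solves the two problems formulated in the introduction of \cite{See18}: the optimal constant is $1/2$, and the optimal estimating function is $x\mapsto\pi x/2$.

\begin{cor}
For any relative position of $\Sigma_0$ and $\Sigma_1$,
$$\arcsin\|P-Q\|\le\frac\pi2\,\frac{\|V\|}d<\frac\pi4,$$
and the first inequality can be an equality for every value of $\|V\|<d/2$.
\end{cor}

This restates the last two assertions of Theorem~\ref{main} and the first point of Proposition~\ref{sharp}, since $\|U_{GL}-P\|$ is the tangent of the maximal angle. For comparison, the bound of \cite{See18} is $\frac12\arcsin(\pi v/d)$ for $v/d\le4/(\pi^2+4)$, and it reaches $\pi/2$ at $v/d=0.4548\ldots$

We end with the leakage out of the model space under the evolution generated by $H$. In \cite{SGF} it is bounded for all times by $(1-4\pi v/d)^{-1/2}-1$, provided $v<d/4\pi$.

\begin{cor}
For every real $t$,
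$$\|(1-P)\,\ee^{-itH}P\|\le\sin\frac{\pi\|V\|}d,$$
and equality can occur for every value of $\|V\|<d/2$.
\end{cor}

The unitary $S=\ee^{-itH}$ belongs to $\cC$ and $\delta S=-[V,S]$, so the bound is given by Theorem~\ref{sine}. In the first example of Proposition~\ref{sharp}, take $t=\pi/d$. Then $\ee^{-itH_0}$ is the translation by $\pi$, so that $\ee^{-itH}P=\ee^{-2i\varphi}P$. Hence $(1-P)\ee^{-itH}P=-i\sin(2\varphi)P$, which has norm $\sin(\pi v/d)$.

\end{document}
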